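\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=black]{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

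\title{An \'etale group scheme without enough representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a commutative affine \'etale group scheme over a normal affine threefold which has no faithful representation on a vector bundle, even formally locally.
Its classifying stack is a Deligne--Mumford stack with affine diagonal which is not locally a quotient stack, although it carries a faithful topological vector bundle.
The obstruction is a form of the Bogomolov inequality.
\end{abstract}

\section{Introduction}

A \emph{quotient stack} is an algebraic stack of the form $Y/\GL_n$, where $Y$ is an algebraic space.
Such a presentation amounts to a \emph{faithful} vector bundle, one on whose fibers the stabilizers act faithfully \cite[Lemma 2.12]{ehkv}.
On the classifying stack $\BB G$ of a group scheme $G\to B$, this is a faithful representation of $G$ on a vector bundle over $B$.

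Pardon \cite{pardon} proved that faithful vector bundles exist on all reasonable separated topological stacks with finite stabilizers, and he noted that the algebraic problem appears to be much harder.
That problem was raised by Edidin--Hassett--Kresch--Vistoli \cite{ehkv}, who found a counterexample with non-affine diagonal.
Totaro \cite{totaro} asked whether every Noetherian stack with affine diagonal has the \emph{resolution property} (every coherent sheaf is a quotient of a vector bundle), which would make it a quotient stack \cite{totaro,gross}.
For positive results see Kresch--Vistoli \cite{kreschvistoli} and Gabber's theorem \cite{dejong}.

In the familiar cases the difficulty is purely global.
A separated Deligne--Mumford stack is a quotient by a finite group \'etale locally on its coarse space \cite[Lemma 2.2.3]{av}, and Alper--Hall--Rydh \cite{ahr} prove an analogous statement for good moduli spaces.
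Similarly, finite flat group schemes have their regular representations, reductive group schemes have faithful representations \'etale locally \cite{gille}, and flat affine group schemes of finite type over a Dedekind domain have faithful representations \cite[1.4.5]{bt2}.

We show that for Deligne--Mumford stacks with affine diagonal there is a \emph{local} obstruction, and that it has no topological counterpart.
Fix an algebraically closed field $k$ of characteristic zero.

\begin{theorem}\label{main}
There exist a normal affine threefold $B$ over $k$, a closed point $o\in B$, and a commutative affine \'etale group scheme $G\to B$ with $G_o=\ZZ/2$ having the following property.
For every Noetherian scheme $B'$ flat over $B$ and every representation of $G_{B'}$ on a vector bundle $E$ over $B'$, the group $G_o$ acts trivially on the fibers of $E$ at all points over $o$.
In particular, $G$ has no faithful representation over the completed local ring of $B$ at $o$.
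\end{theorem}

The example is explicit: $B$ is the anticanonical cone over the del Pezzo surface $S$ of degree six, and the fibers of $G$ are $\ZZ/2$, $(\ZZ/2)^2$, and $(\ZZ/2)^3$.
It is described in \S\ref{groupsec}, where Theorem \ref{main} is translated into the insolubility of a system of matrix equations.

The proof has two steps.
In \S\ref{ineqsec} we prove a Bogomolov inequality, with a gap proportional to the rank, for bundles on $S$ carrying three commuting operators with poles of unrestricted order (Theorem \ref{inequality}).
In \S\ref{truncsec} we truncate a formal representation to obtain such bundles of unbounded rank and bounded gap.

The use of Bogomolov's inequality at the vertex of a cone comes from the recent counterexamples to the small Cohen--Macaulay conjecture.
Anghel \cite{anghel} treated graded modules by comparing Harder--Narasimhan polygons, and we use that comparison in \S\ref{truncsec}.
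Ungraded modules were treated by OpenAI \cite{openai} and Anghel--Chindea \cite{anghelchindea}; our truncation is in the same spirit.
These works concern modules over a fixed ring.
A representation of an \'etale group scheme comes with no bound on the order of its poles, and handling this is the new content of \S\ref{ineqsec}.

Two consequences are deduced in \S\ref{stacksec}.

\begin{corollary}\label{stack}
The stack $\BB G$ is a normal Deligne--Mumford stack of finite type over $k$, with affine diagonal and coarse space $B$.
For every Noetherian scheme $B'$ flat over $B$ with a point over $o$, the stack $\BB G\times_BB'$ is not a quotient stack and does not have the resolution property.
\end{corollary}

\begin{corollary}\label{brauer}
There exist an integral scheme $X$ with affine diagonal, \'etale and of finite type over $B$, and a $2$-torsion class $\alpha\in H^2(X,\GG_m)$, such that for $B'$ as in Corollary \ref{stack} the pullback of $\alpha$ to $X\times_BB'$ is not represented by an Azumaya algebra.
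\end{corollary}

Taking $B'$ to be the local scheme at $o$ gives a semilocal example, with four closed points.
In \S\ref{topsec} we verify that the conclusion of Pardon's theorem does hold for our stack.

\begin{proposition}\label{topological}
For $k=\CC$, the group $G(\CC)\to B(\CC)$ has a faithful continuous representation on a trivial complex vector bundle of rank eight.
\end{proposition}

\begin{remark}
These results fall short of the question posed in \cite{pardon}, which concerns \emph{separated} stacks: $\BB G$ is not separated, and a separated stack cannot fail locally in this way.
\end{remark}

\begin{remark}
We were also unable to decide whether Theorem \ref{main} can hold with $B$ smooth, and we expect that a different idea is needed.
Over a smooth base of dimension $d$, an \'etale group scheme acting on a coherent sheaf $\cF$ of rank $r>0$ also acts on its sheaf of $n$-jets.
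This sheaf has rank $r\binom{n+d}d$, and its fiber $\cF/\mathfrak m_x^{n+1}\cF$ at a closed point $x$ has dimension $r\binom{n+d}d+O(n^{d-1})$.
Thus there are representations which are arbitrarily close to being locally free, relative to their rank.
\end{remark}

\section{The group scheme}\label{groupsec}

Throughout, $a$ ranges over $\ZZ/3$, and $b,c$ denote the other two indices.

Let $S$ be the blowup of $\PP^2$ at the three coordinate points $p_a$.
Write $e_a$ for the exceptional curve over $p_a$ and $\ell_a$ for the strict transform of $\{x_a=0\}$.
These six $(-1)$-curves form a hexagon, in which $e_a$ is opposite to $\ell_a$.
The functions $\varphi_a=x_{a+1}/x_{a+2}$ define morphisms $S\to\PP^1$ and satisfy
\begin{equation}\label{divisors}
\varphi_1\varphi_2\varphi_3=1,\qquad\dv\varphi_a=\ell_{a+1}+e_{a+2}-\ell_{a+2}-e_{a+1}.
\end{equation}
Put
\begin{equation*}
F_a=\varphi_{a+1}^{-1}(2),\qquad D_a=e_a\cup\ell_a\cup F_a,\qquad D=D_1\cup D_2\cup D_3,\qquad U_a=S\setminus(D_b\cup D_c).
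\end{equation*}
(This is a subconfiguration of the branch locus of Burniat's surfaces \cite{burniat}.)
The function $\varphi_a$ is a unit on $U_a$, and any two of the $U_a$ intersect in $S\setminus D$.

\begin{lemma}\label{configuration}
The divisor $D$ has simple normal crossings, and $D_1\cap D_2\cap D_3=\varnothing$.
Each $D_a$ is a disjoint union of smooth curves of self-intersection $-1$, $-1$, and $0$.
Each $U_a$ is affine.
\end{lemma}

\begin{proof}
The curve $F_a$ is a smooth fiber of $\varphi_{a+1}$.
It meets the hexagon transversally in one point of $e_{a+1}$ and one point of $\ell_{a+1}$, and it misses the other four sides by \eqref{divisors}.
Two of the $F_a$ meet transversally in a single point, which lies off the hexagon, and off the third because $2^3\ne1$.
This proves the first two sentences.
The pair $(\varphi_a,\varphi_{a+2})$ identifies $\varphi_a^{-1}(\GG_m)$ with $\GG_m\times\PP^1$, and hence identifies $U_a$ with $(\GG_m\setminus\{2\})\times(\PP^1\setminus\{2\})$.
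\end{proof}

Let $H=-K_S$, which is ample, and let
\begin{equation*}
A=\bigoplus_{n\geq0}H^0(S,nH),\qquad B=\Spec A,\qquad\hat A=\prod_{n\geq0}H^0(S,nH).
\end{equation*}
Thus $B$ is a normal affine threefold, and $\hat A$ is its completed local ring at the vertex $o$.
Let $V_a$ and $V$ be the inverse images of $U_a$ and $S\setminus D$ under the $\GG_m$-torsor $B\setminus o\to S$.
By Lemma \ref{configuration}, $V_a$ is affine, with coordinate ring $\bigoplus_{n\in\ZZ}H^0(U_a,nH)$.

\begin{definition}
Let $\tilde V_a\to V_a$ be the \'etale double cover $\{s^2=\varphi_a\}$, and let
\begin{equation*}
G=(B\times\{\pm1\})\sqcup\tilde V_1\sqcup\tilde V_2\sqcup\tilde V_3.
\end{equation*}
We write $\varepsilon$ for the section $-1$.
Multiplication over $B$ is defined as follows.
On $B\times\{\pm1\}$ it is the usual one, and $\varepsilon$ acts on $\tilde V_a$ by $s\mapsto-s$.
The product of $s,s'\in\tilde V_a$ is $s/s'\in\{\pm1\}$.
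The product of $s\in\tilde V_a$ and $s'\in\tilde V_b$ (which lie over a point of $V$) is $1/ss'\in\tilde V_c$.
\end{definition}

Over a point of $V$, choose $s_a\in\tilde V_a$ with $s_1s_2s_3=1$ as numbers.
The rules above then identify the fiber with $(\ZZ/2)^3$, with basis $\varepsilon,s_1,s_2$.
Since $G$ is \'etale and separated over $B$, the group axioms hold everywhere.
Thus $G$ is a commutative affine \'etale group scheme, and $G_o=\{1,\varepsilon\}$.

\begin{lemma}\label{matrices}
Let $E$ be a vector bundle on a $B$-scheme.
Representations of $G$ on $E$ in which $\varepsilon$ acts by $-1$ correspond to triples of automorphisms $u_a$ of $E|_{V_a}$ satisfying
\begin{equation}\label{relations}
u_a^2=\varphi_a\ \text{ over }V_a,\qquad u_1u_2u_3=1\ \text{ over }V.
\end{equation}
Any such $u_a$ commute over $V$.
\end{lemma}

\begin{proof}
The relations give $(u_1u_2)^2=\varphi_1\varphi_2=u_1^2u_2^2$, whence commutativity.
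Given a representation $\tau$, the automorphism $s\cdot\tau(s)$ over $\tilde V_a$ is invariant under $s\mapsto-s$, so it descends to an automorphism $u_a$ over $V_a$.
Conversely, given $u_a$, put $\tau(s)=u_a/s$.
The multiplication rules for $G$ translate into \eqref{relations}.
\end{proof}

Theorem \ref{main} will follow from this statement.

\begin{theorem}\label{nomatrices}
For $r\geq1$, there are no matrices $u_a\in\GL_r(\hat A\otimes_A\cO(V_a))$ satisfying \eqref{relations}.
\end{theorem}

\section{The main inequality}\label{ineqsec}

We first explain the idea.
Suppose the matrices $u_a$ were homogeneous.
They would then act on a bundle $\bigoplus_i\cO(n_iH)$ over $S$, and for such a bundle Bogomolov's inequality is an equality.
We would like to show that the presence of the $u_a$ makes it strict.

Along a component $C$ of $D_a$, the operator $u_b$ has a pole, so it moves the lattice of our bundle at $C$ to a second lattice.
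Slide the first lattice toward the midpoint of the two.
Since $C^2\leq0$, the second Chern character $\ch_2$ is concave along this path.
The cross terms coming from different curves $D_a$ cancel by symmetry, because there are no triple points.
Hence $\ch_2$ increases as we slide.
At the midpoint the $u_a$ have no poles left, and the usual Bogomolov inequality applies.
Moreover the distance travelled cannot be small when $C$ is a side of the hexagon, since $\varphi_b$ has odd order there.

The one complication is that the bundle may become unstable on the way.
When this happens we pass to the graded pieces and use induction on the rank, as in the arguments by change of polarization in \cite{langer}.
To implement this we need lattices with rational weights.

\medskip

Let $K=k(S)$, and let $W$ be a $K$-vector space of dimension $r$.
A \emph{norm} on $W$ at a prime divisor $C\subseteq S$ is a function of the form
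\begin{equation*}
\nu\Bigl(\sum_if_iw_i\Bigr)=\min_i\bigl(v_C(f_i)+x_i\bigr),
\end{equation*}
where $w_1,\ldots,w_r$ is a basis and $x\in\QQ^r$.
We say that the basis \emph{splits} $\nu$ with \emph{weights} $x_i$.
Integer-valued norms correspond to lattices $\{\nu\geq0\}$.

We use the following standard facts \cite{goldmaniwahori,btclassical}.
Any two norms at $C$ are split by a common basis.
Any norm is split by a basis adapted to a given flag.
Norms induce norms on subquotients, exterior powers, and extensions of scalars.
The multiset of weights modulo $\ZZ$ depends only on $\nu$.

\begin{definition}
A \emph{weighted bundle} $E$ is a space $W$ with a norm $\nu_C$ at every prime divisor $C$.
We require that $\nu_C$ be integer-valued for $C\not\subseteq D$, and that some basis of $W$ split all but finitely many $\nu_C$ with weights zero.
\end{definition}

If all $\nu_C$ are integer-valued, then $E$ is the same as a reflexive sheaf on $S$, that is, a vector bundle.
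In general, Kawamata's covering lemma \cite[Theorem 1-1-1]{kmm} provides, for any $n$, a finite Galois cover $\rho:S'\to S$ by a smooth projective surface such that $\rho^*C$ is divisible by $n$ for every component $C$ of $D$.
If $n$ clears the denominators of the weights, the extended norms define a vector bundle $\rho^*E$ on $S'$, and we put
\begin{equation*}
\ch_2(E)=\frac{\ch_2(\rho^*E)}{\deg\rho}\in\QQ.
\end{equation*}
This does not depend on $\rho$, since two such bundles have the same pullback to a common finite normal cover.
The \emph{degree} $c_1(E)\cdot H$ is defined in the same way.
A subspace $N\subseteq W$ with basis $n_1,\ldots,n_j$ is itself a weighted bundle, of degree
\begin{equation}\label{degree}
\deg_EN=\sum_C(H\cdot C)\,\nu_C(n_1\wedge\cdots\wedge n_j).
\end{equation}
Its \emph{slope} is $\deg_EN/j$.

\begin{lemma}\label{graded}
If $E_i$ are the graded pieces of $E$ for a filtration of $W$, then $\deg E=\sum_i\deg E_i$ and $\ch_2(E)\leq\sum_i\ch_2(E_i)$.
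\end{lemma}

\begin{proof}
The bundle $\rho^*E$ is filtered by torsion-free sheaves with reflexive hulls $\rho^*E_i$.
Passing to the reflexive hull preserves $c_1$ and increases $\ch_2$ by the length of the cokernel.
\end{proof}

\begin{lemma}[Bogomolov]\label{bogomolov}
If no nonzero subspace of $W$ has greater slope than $W$, then $\ch_2(E)\leq(\deg E)^2/(2rH^2)$.
\end{lemma}

\begin{proof}
The maximal destabilizing subsheaf of $\rho^*E$ for $\rho^*H$ is Galois invariant, so it comes from a subspace of $W$.
Hence $\rho^*E$ is semistable.
Bogomolov's inequality \cite[Theorem 3.4.1]{hl} gives $\ch_2\leq c_1^2/2r$, and the Hodge index theorem finishes the proof.
\end{proof}

The next two lemmas describe how $\ch_2$ depends on the norms along $D$.
The proof of the first is the standard passage from supermodularity to discrete midpoint concavity \cite{murota}.

\begin{lemma}[Concavity]\label{concave}
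Fix a weighted bundle, a component $C$ of $D$, and a basis of $W$.
For $x\in\QQ^r$, let $E_x$ be obtained by replacing the norm at $C$ by the one split by this basis with weights $x$.
Then $f(x)=\ch_2(E_x)-\frac12C^2|x|^2$ is concave on $\QQ^r$.
\end{lemma}

\begin{proof}
Write $x\wedge y$ and $x\vee y$ for the coordinatewise minimum and maximum.
On a suitable cover, the intersection of $\rho^*E_x$ and $\rho^*E_y$ is $\rho^*E_{x\wedge y}$, and their sum has reflexive hull $\rho^*E_{x\vee y}$.
Since $|x\wedge y|^2+|x\vee y|^2=|x|^2+|y|^2$, we obtain
\begin{equation}\label{supermodular}
f(x\wedge y)+f(x\vee y)\geq f(x)+f(y).
\end{equation}
Let $\mathbf1=(1,\ldots,1)$.
Adding $t\mathbf1$ to $x$ twists $E_x$ by $tC$, and $c_1(E_x)=c_1(E_0)+(\sum_ix_i)C$.
It follows that
\begin{equation}\label{translation}
f(x+t\mathbf1)=f(x)+t\,c_1(E_0)\cdot C.
\end{equation}

Given $x$ and $y$, choose a rational $\eta>0$ with $x-y\in2\eta\ZZ^r$.
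Suppose that $m=\max_i(x_i-y_i)$ is positive.
Apply \eqref{supermodular} to $x$ and $y+(m-\eta)\mathbf1$, and use \eqref{translation}.
The result is $f(x')+f(y')\geq f(x)+f(y)$, where $(x_i',y_i')=(x_i-\eta,y_i+\eta)$ if $x_i-y_i=m$, and the other coordinates are unchanged.
Repeating this step, and the same step with $x$ and $y$ exchanged, brings both points to their midpoint.
Thus $f$ is midpoint concave, which over $\QQ$ implies that it is concave.
\end{proof}

\begin{lemma}[Locality]\label{local}
Let $Z_1,\ldots,Z_j$ be unions of components of $D$, no two sharing a component, with $Z_1\cap\cdots\cap Z_j=\varnothing$.
Let $E_s$ for $s\in\{\pm1\}^j$ be weighted bundles on the same space $W$, whose norms along $Z_i$ depend only on $s_i$ and whose other norms do not depend on $s$.
Then $\sum_ss_1\cdots s_j\ch_2(E_s)=0$.
\end{lemma}

\begin{proof}
The sum is an iterated difference.
By comparing both choices along each $Z_i$ with a third which is smaller than both, we may assume that the choices are nested.
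The bundles $\rho^*E_s$ then form a commutative cube of inclusions.
Every point of $S'$ has a neighborhood missing the inverse image of some $Z_i$, and there the maps in the $i$th direction are isomorphisms.
Hence the total complex of the cube is exact.
\end{proof}

We now bring in the operators.

\begin{definition}
An \emph{admissible bundle} is a nonzero weighted bundle with commuting $K$-linear automorphisms $u_a$ of $W$ satisfying $u_a^2=\varphi_a$ and $u_1u_2u_3=1$, such that $\nu_C\circ u_a=\nu_C$ whenever $C\not\subseteq D_b\cup D_c$.
A subspace of $W$ is \emph{invariant} if the $u_a$ preserve it.
\end{definition}

Nonzero subquotients by invariant subspaces are again admissible.
We call an admissible bundle \emph{semistable} if no nonzero invariant subspace has greater slope than $W$.
Invariant subspaces are closed under sums and intersections, so the usual argument gives a Harder--Narasimhan filtration by invariant subspaces.
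Let $\mu(E)\in\QQ^r$ be its vector of slopes, each repeated according to rank.

Finally, if $x_1,\ldots,x_r$ are the weights of the norm of $E$ at the curve $e_1$, put
\begin{equation*}
z(E)=\sum_{j=1}^r\exp(2\pi ix_j)\in\CC,\qquad\Phi(E)=\ch_2(E)+\frac{|z(E)|^2}{8\pi^2r}.
\end{equation*}
If $E$ is an ordinary vector bundle then $z(E)=r$.

\begin{example}\label{regular}
Let $E$ be the direct image of the structure sheaf of the normalization of $S$ in $K(\sqrt{\varphi_1},\sqrt{\varphi_2})$.
It is admissible, with $u_a$ acting as multiplication by square roots of $\varphi_a$ whose product is $1$.
It has no proper nonzero invariant subspace.
As $E\cong\cO\oplus\bigoplus_a\cO(-F_a)$, we have $\ch_2(E)=0$ and $|\mu(E)|^2/2H^2=\frac34$.
\end{example}

\begin{lemma}\label{slide}
To every admissible bundle $E$ one can associate admissible bundles $E^\theta$ for $\theta\in[0,1]\cap\QQ$, with the same $W$ and $u_a$, such that $E^1=E$ and:
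\begin{enumerate}
\item $\deg E^\theta=\deg E$, and $\theta\mapsto\deg_{E^\theta}N$ is Lipschitz with a constant independent of $N\subseteq W$.
\item $\deg_{E^0}(u_aN)=\deg_{E^0}N$ for all $N\subseteq W$, and $z(E^0)=0$.
\item $\Phi(E^\theta)\geq\Phi(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a norm $\nu$ at $C$, put
\begin{equation*}
\sigma_a\nu=\nu\circ u_a-\tfrac12v_C(\varphi_a).
\end{equation*}
The $\sigma_a$ are commuting involutions with $\sigma_1\sigma_2\sigma_3=1$.
Applying $\sigma_a$ at every $C$ turns a weighted bundle $E'$ on $W$ into another one, which $u_a$ identifies with the twist of $E'$ by the numerically trivial $\QQ$-divisor $-\frac12\dv\varphi_a$.
Therefore
\begin{equation}\label{symmetry}
\ch_2(\sigma_aE')=\ch_2(E'),\qquad\deg_{\sigma_aE'}N=\deg_{E'}(u_aN).
\end{equation}

For $C\not\subseteq D$, the norm $\nu_C$ of $E$ is fixed by all three involutions.
For $C\subseteq D_a$ it is fixed by $\sigma_a$, so $\sigma_b\nu_C=\sigma_c\nu_C$; call this norm $\nu_C^*$.
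Choose a basis splitting both $\nu_C$ and $\nu_C^*$, and write their weights as $m_C+y_C$ and $m_C-y_C$ with $m_C,y_C\in\QQ^r$.
Since $(\det u_b)^2=\varphi_b^r$, the two norms agree on $\bigwedge^rW$, so the coordinates of $y_C$ sum to zero.

For rational $\theta\in[-1,1]$, let $\nu_C^\theta$ be the norm split by this basis with weights $m_C+\theta y_C$.
It is the smallest norm which is pointwise at least $\frac{1+\theta}2\nu_C+\frac{1-\theta}2\nu_C^*$.
This description does not involve the basis, and it shows that
\begin{equation}\label{reflect}
\sigma_a\nu_C^\theta=\nu_C^\theta,\qquad\sigma_b\nu_C^\theta=\sigma_c\nu_C^\theta=\nu_C^{-\theta}\qquad(C\subseteq D_a).
\end{equation}
Let $E(\theta_1,\theta_2,\theta_3)$ have the norms $\nu_C^{\theta_a}$ along $D_a$ and the original norms elsewhere, and put $E^\theta=E(\theta,\theta,\theta)$.
These bundles are admissible by \eqref{reflect}.

Assertion 1 follows from \eqref{degree}.
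By \eqref{reflect} we have $\sigma_aE^0=E^0$, so the first half of assertion 2 follows from \eqref{symmetry}.
Since $v_{e_1}(\varphi_2)=1$, the involution $\sigma_2$ shifts the weights at $e_1$ by $\frac12$ modulo $\ZZ$.
It thus changes the sign of $z$, and $z(E^0)=0$.

We turn to assertion 3.
By \eqref{symmetry} and \eqref{reflect}, $\ch_2E(\theta_1,\theta_2,\theta_3)$ is unchanged when two of the $\theta_a$ change sign.
Lemma \ref{local} for $D_1,D_2,D_3$ says that its sums over the even and the odd sign changes are equal.
It is therefore an even function of each $\theta_a$ separately.

Now consider
\begin{equation*}
g(\theta_1,\theta_2,\theta_3)=\ch_2E(\theta_1,\theta_2,\theta_3)-\frac12\sum_a\theta_a^2\sum_{C\subseteq D_a}C^2|y_C|^2.
\end{equation*}
The components of $D_a$ are disjoint.
So by Lemma \ref{local} with $j=2$, when the other norms are fixed, $\ch_2$ is a sum of functions of the norms at the individual components of $D_a$.
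Lemma \ref{concave} then shows that $g$ is concave in each $\theta_a$.
Being also even, $g$ is nonincreasing in each $\theta_a$ on $[0,1]$.
Since $C^2\leq0$ for all $C\subseteq D$, and $e_1^2=-1$, we conclude that
\begin{equation}\label{gain}
\ch_2(E^\theta)\geq\ch_2(E)+\tfrac12(1-\theta^2)|y_{e_1}|^2.
\end{equation}

On the other hand, $\theta\mapsto z(E^\theta)$ vanishes at $0$ and is Lipschitz with constant $\lambda=2\pi\sqrt r\,|y_{e_1}|$.
Hence $|z(E^\theta)|\leq\lambda\theta$ and $|z(E)|\leq|z(E^\theta)|+\lambda(1-\theta)$, which give
\begin{equation*}
|z(E)|^2-|z(E^\theta)|^2\leq\lambda^2(1-\theta^2)=8\pi^2r\cdot\tfrac12(1-\theta^2)|y_{e_1}|^2.
\end{equation*}
Together with \eqref{gain}, this proves assertion 3.
\end{proof}

\begin{theorem}\label{inequality}
Every admissible bundle $E$ satisfies $\Phi(E)\leq|\mu(E)|^2/2H^2$.
In particular, if $E$ is an ordinary vector bundle of rank $r$, then
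\begin{equation*}
\frac{|\mu(E)|^2}{2H^2}-\ch_2(E)\geq\frac r{8\pi^2}.
\end{equation*}
\end{theorem}

\begin{proof}
We argue by induction on the rank $r$.

Suppose first that $E$ is not semistable, with Harder--Narasimhan quotients $E_i$ of ranks $r_i<r$.
We have $z(E)=\sum_iz(E_i)$, so $|z(E)|^2/r\leq\sum_i|z(E_i)|^2/r_i$ by Cauchy--Schwarz.
With Lemma \ref{graded} this gives $\Phi(E)\leq\sum_i\Phi(E_i)$.
Since $|\mu(E)|^2=\sum_i|\mu(E_i)|^2$, the result follows by induction.

Now suppose that $E$ is semistable, so that $|\mu(E)|^2=(\deg E)^2/r$.
Consider the family $E^\theta$ of Lemma \ref{slide}.

If $E^0$ is semistable, then assertion 2 shows that its maximal destabilizing subspace among \emph{all} subspaces of $W$ is invariant, hence equal to $W$.
Lemma \ref{bogomolov} applies, and
\begin{equation*}
\Phi(E)\leq\Phi(E^0)=\ch_2(E^0)\leq\frac{(\deg E)^2}{2rH^2}.
\end{equation*}

If $E^0$ is not semistable, there are arbitrarily close rational numbers $\theta,\theta'\in[0,1]$ such that $E^{\theta'}$ is semistable and $E^\theta$ is not.
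By assertion 1, every nonzero invariant subspace of $E^\theta$ has slope at most $\deg E/r+O(|\theta-\theta'|)$.
As $\deg E^\theta=\deg E$, it follows that $\mu(E^\theta)=\mu(E)+O(|\theta-\theta'|)$.
The case already treated applies to $E^\theta$, so
\begin{equation*}
\Phi(E)\leq\Phi(E^\theta)\leq\frac{|\mu(E^\theta)|^2}{2H^2}=\frac{|\mu(E)|^2}{2H^2}+O(|\theta-\theta'|).
\end{equation*}
Letting $|\theta-\theta'|\to0$ completes the proof.
\end{proof}

\section{From power series to bundles on the surface}\label{truncsec}

We now deduce Theorem \ref{nomatrices} from Theorem \ref{inequality}, and then Theorem \ref{main}.

For a torsion-free sheaf $\cF$ on $S$, let $\bar\mu(\cF)$ be the vector of slopes of its ordinary Harder--Narasimhan filtration for $H$, and put
\begin{equation*}
\delta(\cF)=\frac{|\bar\mu(\cF)|^2}{2H^2}-\ch_2(\cF).
\end{equation*}
Twisting $\cF$ by $nH$ increases both terms by $n\deg\cF+\frac12n^2H^2\operatorname{rk}\cF$.
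Hence
\begin{equation}\label{twist}
\delta(\cF(nH))=\delta(\cF),\qquad\delta(\cO(nH)^{\oplus r})=0.
\end{equation}

\begin{lemma}\label{majorize}
Let $\cF$ be a torsion-free sheaf whose reflexive hull $E$ is admissible.
If $\cF$ has a filtration with torsion-free quotients $\cG_i$, then
\begin{equation*}
\frac{|\mu(E)|^2}{2H^2}-\ch_2(E)\leq\sum_i\delta(\cG_i).
\end{equation*}
\end{lemma}

\begin{proof}
We have $\ch_2(E)\geq\ch_2(\cF)=\sum_i\ch_2(\cG_i)$.
A subsheaf of $\cF$ of rank $j$ is filtered by subsheaves of the $\cG_i$.
Its degree is therefore at most the sum of the $j$ largest entries in the concatenation of the vectors $\bar\mu(\cG_i)$, with equality for $\cF$ itself.
Applying this to the steps of the Harder--Narasimhan filtration of $E$ shows that $\mu(E)$ is majorized by this concatenation.
By convexity, $|\mu(E)|^2\leq\sum_i|\bar\mu(\cG_i)|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nomatrices}]
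Suppose such matrices $u_a$ exist.
Choose a nonzero rational section $t$ of $\cO(H)$.
It determines compatible homomorphisms from $\hat A$, $\cO(V_a)$, and $\cO(V)$ to $K((t))$.
We may thus regard the $u_a$ as commuting automorphisms of $K((t))^r$ satisfying \eqref{relations}.

For a prime divisor $C\subseteq S$, let $R_C\subseteq K((t))$ be the subring of series $\sum_jf_jt^j$ such that each $f_jt^j$ is a regular section of $\cO(jH)$ at the generic point of $C$.
It contains $\hat A$, and it contains $\cO(V_a)$ if $C$ meets $U_a$.
Hence
\begin{equation}\label{preserve}
u_aR_C^r=R_C^r\qquad\text{for }C\not\subseteq D_b\cup D_c.
\end{equation}

Put $P=K[[t]]^r$.
The quotient $P/t^mP$ is the generic fiber of the bundle $\bigoplus_{0\leq j<m}\cO(jH)^{\oplus r}$.
Given $K$-subspaces $t^mP\subseteq Q'\subseteq Q\subseteq P$, we write $[Q/Q']$ for the quotient of the two corresponding saturated subsheaves of this bundle.
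It is torsion-free and independent of $m$, and its stalk at the generic point of $C$ is the image of $Q\cap R_C^r$ in $Q/Q'$.
A chain of subspaces gives a filtration of sheaves, and
\begin{equation*}
[t^nQ/t^nQ']\cong[Q/Q']\otimes\cO(nH).
\end{equation*}

The $u_a$ need not preserve $P$, so we consider
\begin{equation*}
P'=P\cap u_1P\cap u_2P\cap u_3P.
\end{equation*}
Since $u_a^2$ and $u_au_bu_c^{-1}$ are scalars in $K^\times$, each $u_a$ permutes the four terms and so preserves $P'$.
Moreover $P'$ is a free $K[[t]]$-module of rank $r$, and it contains $t^NP$ for some $N$.

For $n>N$, let $E_n$ be the reflexive hull of $[P'/t^nP']$.
It is a vector bundle of rank $nr$, and it is admissible by \eqref{preserve}.
The chain
\begin{equation*}
P'\supseteq t^NP\supseteq t^{N+1}P\supseteq\cdots\supseteq t^nP\supseteq t^nP'
\end{equation*}
filters $[P'/t^nP']$ with quotients
\begin{equation*}
[P'/t^NP],\qquad\cO(jH)^{\oplus r}\quad(N\leq j<n),\qquad[P/P']\otimes\cO(nH).
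\end{equation*}
Theorem \ref{inequality}, Lemma \ref{majorize}, and \eqref{twist} now give
\begin{equation*}
\frac{nr}{8\pi^2}\leq\delta([P'/t^NP])+\delta([P/P']).
\end{equation*}
The right side does not depend on $n$, so this is false for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E$ be a representation of $G_{B'}$.
The section $\varepsilon$ is central of order two, so its $(-1)$-eigenbundle $E^-$ is a direct summand of $E$ as a representation.
Suppose that $E^-$ has positive rank at some point over $o$.
It then has positive rank at a generic point $y$ of the fiber $B'_o$.

Let $R$ be the completed local ring of $B'$ at $y$, and choose a coefficient field $k'\subseteq R$ containing $k$.
Write $\hat A_{k'}$ for the ring $\hat A$ formed over $k'$.
The induced local homomorphism $\hat A_{k'}\to R$ is finite, because its closed fiber is Artinian with residue field $k'$.
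It is flat by the local criterion, because $R$ is flat over $A$ and the maximal ideal of $o$ generates that of $\hat A_{k'}$.

Thus $E^-\otimes R$ is a nonzero finite free $\hat A_{k'}$-module.
By Lemma \ref{matrices} it carries operators $u_a$ satisfying \eqref{relations}.
After extending $k'$ to its algebraic closure, this contradicts Theorem \ref{nomatrices}.
\end{proof}

\section{From representations to stacks}\label{stacksec}

\begin{proof}[Proof of Corollary \ref{stack}]
Since $G\to B$ is affine and \'etale, $\BB G$ is a Deligne--Mumford stack with affine diagonal, \'etale and of finite type over $B$.
In particular it is normal.
It is a gerbe over $B$, so $B$ is its coarse space.

Vector bundles on $\BB G\times_BB'$ are representations of $G_{B'}$.
By Theorem \ref{main} none of them is faithful, so this stack is not a quotient stack.
Over the closed subscheme $B'_o$ the group is the constant group $\{1,\varepsilon\}$.
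Its sign representation is a nonzero coherent sheaf on $\BB G\times_BB'$, and by Theorem \ref{main} it is not a quotient of a vector bundle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{brauer}]
Let $\Gamma=\{0,\gamma_1,\gamma_2,\gamma_3\}$ be the Klein four-group.
The quotient $\bar G=G/\{1,\varepsilon\}=B\sqcup V_1\sqcup V_2\sqcup V_3$ is an open subgroup scheme of $\Gamma\times B$.
Put $X=(\Gamma\times B)/\bar G$.
Concretely, $X$ consists of four copies of $B$ indexed by $\Gamma$, with copies $\gamma$ and $\gamma+\gamma_a$ glued along $V_a$.
It is integral and \'etale over $B$, and its diagonal is affine because the $V_a$ are affine.

The map $X\to\BB\bar G$ is a pullback of $B\to B\times\BB\Gamma$, so it is finite \'etale.
Let $\alpha\in H^2(X,\GG_m)$ be the class induced by the $\mu_2$-gerbe
\begin{equation*}
\mathcal X=X\times_{\BB\bar G}\BB G\to X.
\end{equation*}
An Azumaya algebra representing $\alpha$ over $X\times_BB'$ would give a vector bundle of everywhere positive rank on $\mathcal X\times_BB'$ on which $\varepsilon$ acts by $-1$ \cite{ehkv,dejong}.
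Its direct image under the finite \'etale map to $\BB G\times_BB'$ would contradict Theorem \ref{main}.
\end{proof}

\section{Continuous representations}\label{topsec}

\begin{proof}[Proof of Proposition \ref{topological}]
Pull back the rank four bundle of Example \ref{regular} to $B\setminus o$.
By Lemma \ref{matrices} we obtain a representation $E$ of $G$ over $B\setminus o$ in which $\varepsilon$ acts by $-1$.
The points of $\tilde V_a$ act with trace zero, so $E$ is faithful.
The representation $E\oplus E^\vee$ is also faithful, $\varepsilon$ acts on it by $-1$, and its first Chern class vanishes.

The space $(B\setminus o)(\CC)$ is homotopy equivalent to a circle bundle $L$ over $S(\CC)$ with Euler class $\pm H$.
Since $H\cdot e_1=1$ and $H^3(S(\CC);\ZZ)=0$, the Gysin sequence gives $H^4(L;\ZZ)=0$.
The structure group of $E\oplus E^\vee$ reduces to $SU(8)$, whose only nonzero homotopy group in degrees less than five is $\pi_3=\ZZ$.
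As $L$ has dimension five, $E\oplus E^\vee$ is topologically trivial.

Choose a trivialization and use it to extend the bundle over $o$.
The components $\tilde V_a$ of $G$ lie over $B\setminus o$, where their action is already defined, and we let $\varepsilon$ act by $-1$ everywhere.
This is the required representation.
\end{proof}

\end{document}
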